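\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\prb}{\mathcal{P}}
\newcommand{\Hil}{\mathrm{H}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

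\begin{document}

\title[Log-Gases with Non-Convex Confinement]{Uniform Logarithmic Sobolev Inequalities for Log-Gases and Matrix Models with Non-Convex Confinement in One Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ particles on the line that repel each other logarithmically and are confined by a smooth potential $V$, which is assumed to be uniformly convex near infinity only.
Our main result determines all such $V$ for which the Gibbs measure satisfies a logarithmic Sobolev inequality with a constant of order $1/N$.
This happens if and only if an explicit function built from the equilibrium measure has no multiple real zero.
The same condition is necessary and sufficient for the real symmetric and Hermitian one-matrix models, and for the free logarithmic Sobolev inequality.
For the double well $V(x)=x^4/4+cx^2/2$ it reads $c>-2$, whereas convexity requires $c\ge0$.
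The proof rests on a hidden convexity of the energy as a function of the inverse distribution function.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup and results}
We consider the \emph{log-gas}, or $\beta$-ensemble,
\begin{equation}\label{eq:PN}
\dd\PP_N(x)=\frac1{Z_N}e^{-\beta N E_N(x)}\dd x,\qquad
E_N(x)=\frac12\sum_{i=1}^NV(x_i)-\frac1N\sum_{i<j}\log(x_j-x_i),
\end{equation}
on the set $\Delta_N=\{x\in\R^N:x_1<\dots<x_N\}$.
The parameter $\beta>0$ is fixed, and the \emph{confining potential} satisfies
\begin{equation}\label{eq:V}
V\in C^\infty(\R),\qquad \liminf_{|x|\to\infty}V''(x)>0 .
\end{equation}
We ask for which $V$ there is a constant $C$ such that the \emph{logarithmic Sobolev inequality}
\begin{equation}\label{eq:LSI}
\Ent_{\PP_N}(f^2)\le\frac CN\int|\nabla f|^2\dd\PP_N
\end{equation}
holds for all $N\ge1$ and all bounded Lipschitz functions $f$ on $\Delta_N$.
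The factor $1/N$ is the one found in the Gaussian case $V(x)=x^2/2$.

The question has a counterpart for $N=\infty$.
The empirical measure $\mu_x=\frac1N\sum_i\delta_{x_i}$ concentrates at the \emph{equilibrium measure} $\mu_V$, which is the minimizer of
\[
\cE[\mu]=\int V\dd\mu-\iint\log|x-y|\dd\mu(x)\dd\mu(y)
\]
among probability measures. The Wasserstein gradient flow of $\frac12\cE$ is the \emph{free Fokker--Planck equation}
\begin{equation}\label{eq:FP}
\partial_t\mu=\partial_x(u_\mu\,\mu),\qquad u_\mu=\tfrac12V'-\Hil\mu,\qquad
\Hil\mu(x)=\mathrm{p.v.}\!\int\frac{\dd\mu(y)}{x-y}.
\end{equation}
We define the dissipation by $\cD[\mu]=\int u_\mu^2\dd\mu$ if $\mu$ has a density in $L^3(\R)$, and by $\cD[\mu]=\infty$ otherwise.
The \emph{free logarithmic Sobolev inequality} is the estimate
\begin{equation}\label{eq:free}
\cE[\mu]-\cE[\mu_V]\le C_*\,\cD[\mu]\qquad\text{for all probability measures }\mu .
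\end{equation}

If $\inf V''>0$, then $E_N$ is uniformly convex on $\Delta_N$, and \eqref{eq:LSI} follows from the Bakry--\'Emery criterion.
A general $V$ differs from a uniformly convex potential by a bounded function, but this observation only gives a constant of size $e^{CN^2}$.
Some loss is unavoidable, since a deep secondary well can trap particles.
On the other hand, the repulsion pushes particles over shallow barriers.
What matters is therefore the total force $u_{\mu_V}$ felt by a particle at equilibrium. Both this force and the density of $\mu_V$ are encoded in the smooth function
\begin{equation}\label{eq:Q}
Q(x)=\frac14V'(x)^2-\int\frac{V'(x)-V'(y)}{x-y}\dd\mu_V(y).
\end{equation}
We call $V$ \emph{non-degenerate} if there is no $x\in\R$ with $Q(x)=Q'(x)=0$.
By Proposition \ref{prp:onecut}, this means that $\mu_V$ lives on one interval, that its density is positive inside and vanishes like a square root at both ends, and that $u_{\mu_V}$ has no zero outside that interval.

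Our results are collected in Theorem \ref{thm:main} and Corollary \ref{cor:flow}.
\begin{itemize}
\item For each $\beta>0$, the uniform inequality \eqref{eq:LSI} holds if and only if $V$ is non-degenerate.
\item For $\beta\in\{1,2\}$, the same is true for the one-matrix model $\exp(-\frac{\beta N}2\Tr V(M))\dd M$, with arbitrary functions of the matrix entries.
\item The free inequality \eqref{eq:free} holds if and only if $V$ is non-degenerate. In that case solutions of \eqref{eq:FP} converge to $\mu_V$ exponentially fast.
\end{itemize}

The method comes from the work of Di Francesco, Fornasier, H\"utter and Matthes \cite{DFHM} on gradient flows with power repulsion and attraction.
They rewrite the nonlocal problem for the inverse distribution function, where it can be treated by monotonicity, and they identify limits by compactness and vanishing dissipation.
We apply both ideas to the Gibbs measure.
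An ordered configuration is the inverse distribution function of its empirical measure.
In this variable, a \emph{narrow} neighborhood of $\mu_V$ is convex, and it stays convex under every increasing change of the space coordinate.
One explicit change of coordinate makes the energy uniformly convex on such a neighborhood.
Outside of it, a comparison of distribution functions excludes steady states, and compactness turns this into a lower bound on the dissipation.

\subsection{Motivation: relaxation of matrix models}
For $\beta\ge1$, the measure $\PP_N$ is the invariant law of the Dyson Brownian motion
\begin{equation}\label{eq:DBM}
\mathrm{d}x_i=\sqrt{\tfrac2{\beta N}}\dd B_i+\Big(\frac1N\sum_{j\ne i}\frac1{x_i-x_j}-\frac12V'(x_i)\Big)\dd t ,
\end{equation}
whose mean-field limit is \eqref{eq:FP}.
Inequality \eqref{eq:LSI} says that the relative entropy decays along \eqref{eq:DBM} at the rate $4/(\beta C)$, whatever the value of $N$.
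It also gives Gaussian concentration at scale $N^{-1/2}$ for \emph{all} Lipschitz functions of the configuration; see \cite[Chapter 5]{BGL} for both facts.
The matrix version gives the same conclusions for the Langevin dynamics of the entries.

The basic example is the quartic model $V(x)=\frac14x^4+\frac c2x^2$, see \cite{BIPZ,DGM}.
For $c\ge-2$, the support of $\mu_V$ is $[-b,b]$ with $b^2=\frac23(\sqrt{c^2+12}-c)$, and
\[
Q(x)=\tfrac14\Big(x^2+\tfrac13\big(2c+\sqrt{c^2+12}\big)\Big)^2(x^2-b^2).
\]
For $c<-2$, the support consists of two intervals.
Hence all three inequalities hold exactly for $c>-2$, that is, up to the phase transition of the model.

\subsection{Results from the literature}
For uniformly convex $V$, inequality \eqref{eq:LSI} and its matrix version are classical, see \cite[Section 4.4]{AGZ}.
Chafa\"i and Lehec \cite{CL} studied the optimal constants, and Rosenzweig and Serfaty \cite{RS} used such inequalities to prove generation of chaos.
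Biane \cite{Biane} deduced \eqref{eq:free} from the matrix inequality in the same convex setting, and Ledoux and Popescu \cite{LP} gave a proof by mass transport.

Much less is known without convexity.
Biane and Speicher \cite{BS} showed that \eqref{eq:FP} need not converge to $\mu_V$, so some hypothesis is necessary.
Convergence for the quartic model with $-2\le c<0$ was conjectured by Li, Li and Xie \cite{LLX} and proved, without a rate, by Donati-Martin, Groux and Ma\"ida \cite{DGM}.
Ma\"ida and Maurel-Segala \cite{MM} obtained a free transport inequality for the distance $W_1$ and general $V$.
The work closest to ours is that of Bourgade, Erd\H os and Yau \cite{BEY}.
For one-interval potentials, they add penalty terms to $E_N$ and obtain a \emph{modified} measure that satisfies a logarithmic Sobolev inequality.
This suffices for universality, but does not give \eqref{eq:LSI} for $\PP_N$.
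Criteria for uniform inequalities in mean-field systems, such as those discussed in \cite{BBD,DGPS}, concern the different regime $\beta\sim1/N$ with less singular interactions.
To our knowledge, neither \eqref{eq:LSI} nor \eqref{eq:free} was known for the whole range $-2<c<0$ of the quartic model, and no characterization of the admissible potentials was available.

Several of our tools are borrowed.
The function $Q$ is the spectral curve of \cite{BIPZ,DKM}, and for polynomial $V$ non-degeneracy is the hypothesis in Johansson's central limit theorem \cite{Joh}.
Changes of variables in $\beta$-ensembles, and the operator $\Xi_\mu$ below, appear in \cite{BFG,Shc}.
Diagonal weights as a substitute for convexity are used in \cite{ABJ}.
A maximum principle for the distribution function underlies the viscosity solutions of \cite{BKM,BDLL}.
The combination of a local inequality with a Lyapunov estimate follows the scheme of \cite{CGW,MS}.

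\subsection{Structure of the paper}
Section \ref{sec:pseudo} expresses narrow neighborhoods and the Hessian of the energy through the pseudo-inverse.
Section \ref{sec:steady} describes the steady states of \eqref{eq:FP} and proves uniqueness in the non-degenerate case.
The main theorem is stated and proved in Section \ref{sec:LSI}, except for the passage from eigenvalues to matrices, which is done in Appendix \ref{sec:matrix}.

\subsection*{Notations}
The set $\prb(\R)$ of probability measures carries the narrow topology.
For a probability measure $P$ and $g\ge0$, we write $\Ent_P(g)=\int g\log g\dd P-\int g\dd P\,\log\int g\dd P$.
We set $t^\pm=\max(\pm t,0)$.
Difference quotients of smooth functions are extended to the diagonal by continuity.
Constants $C$ may change from line to line. They depend on $V$, on $\beta$ and on auxiliary objects that have been fixed, but never on $N$ or on the test function $f$.

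\section{The Pseudo-inverse}\label{sec:pseudo}

\subsection{Definition and elementary properties}
\begin{definition}[Pseudo-inverse and L\'evy distance]
For $\mu\in\prb(\R)$ let $F_\mu(t)=\mu((-\infty,t])$, and let $X_\mu(z)=\inf\{t:F_\mu(t)>z\}$, $0<z<1$, be its \emph{pseudo-inverse}. The \emph{L\'evy distance} is
\[
d_L(\mu,\nu)=\inf\{\eps>0:\ F_\nu(t-\eps)-\eps\le F_\mu(t)\le F_\nu(t+\eps)+\eps\ \text{ for all }t\in\R\}.
\]
\end{definition}
The distance $d_L$ metrizes narrow convergence.
For $x\in\Delta_N$, the function $X_{\mu_x}$ takes the value $x_i$ on $(\frac{i-1}N,\frac iN)$, so the coordinates on $\Delta_N$ are the values of the pseudo-inverse.
We write $\delta(x)=d_L(\mu_x,\mu_V)$, and we let maps $T:\R\to\R$ act on $\Delta_N$ coordinatewise.

\begin{lemma}[Convexity of narrow neighborhoods]\label{lem:levy}
The function $\delta$ is $1$-Lipschitz on $\Delta_N$. For every $\eps>0$ and every increasing homeomorphism $T$ of $\R$, the set $\{y\in\Delta_N:\delta(Ty)<\eps\}$ is open and convex.
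\end{lemma}
\begin{proof}
The first claim follows from $d_L(\mu_x,\mu_{x'})\le\max_i|x_i-x_i'|$, and it implies openness.
Let $y''$ be a convex combination of $y,y'\in\Delta_N$, and let $x,x',x''$ be the images under $T$.
Each $x_i''$ lies between $x_i$ and $x_i'$. As all three vectors are ordered,
\[
\min(F_{\mu_x},F_{\mu_{x'}})\le F_{\mu_{x''}}\le\max(F_{\mu_x},F_{\mu_{x'}}).
\]
Hence $\delta(x'')\le\max(\delta(x),\delta(x'))$.
\end{proof}

\subsection{The transformed energy}
Let $\xi$ be smooth and bounded with bounded derivative, and let $\int|V'|\dd\mu<\infty$. We put
\begin{align*}
\Lambda_\xi[\mu]&=\int V'\xi\dd\mu-\iint\frac{\xi(s)-\xi(t)}{s-t}\dd\mu(s)\dd\mu(t),\\
\Xi_\mu\xi(s)&=\frac12V'(s)\xi(s)-\int\frac{\xi(s)-\xi(t)}{s-t}\dd\mu(t).
\end{align*}
Direct differentiation gives, for $x\in\Delta_N$,
\begin{gather}
\sum_j\big(\beta N\xi(x_j)\,\partial_jE_N(x)-\xi'(x_j)\big)=\frac{\beta N^2}2\Lambda_\xi[\mu_x]+\Big(\frac\beta2-1\Big)\sum_j\xi'(x_j),\label{eq:first}\\
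\partial_{x_i}\Lambda_\xi[\mu_x]=\frac2N(\Xi_{\mu_x}\xi)'(x_i).\label{eq:second}
\end{gather}

\begin{lemma}[Hessian in a new coordinate]\label{lem:hess}
Let $\varphi\in C^\infty(\R)$ be positive and constant outside a compact set, and let $T$ solve $T'=\varphi\circ T$, $T(0)=0$.
If $x=Ty$ has law $\PP_N$, then $y$ has a density proportional to $e^{-U}$ on $\Delta_N$, where
\[
\nabla^2U(y)\ge\min_i\ \varphi(x_i)\Big[\beta N\,(\Xi_{\mu_x}\varphi)'(x_i)+\Big(\frac\beta2-1\Big)\varphi''(x_i)\Big]\,\mathrm{Id}.
\]
\end{lemma}
\begin{proof}
We have $U(y)=\beta NE_N(x)-\sum_j\log\varphi(x_j)$ and $\partial_{y_j}=\varphi(x_j)\partial_{x_j}$.
The off-diagonal entries of the Hessian are
\[
U_{ij}=-\beta\,\frac{\varphi(x_i)\varphi(x_j)}{(x_i-x_j)^2}<0 .
\]
The function $\sum_j\partial_{y_j}U$ is the left-hand side of \eqref{eq:first} with $\xi=\varphi$.
By \eqref{eq:second}, the row sum $r_i=\sum_jU_{ij}$ is therefore the $i$th term in the minimum above. Finally,
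\[
\sum_{i,j}U_{ij}v_iv_j=\sum_ir_iv_i^2-\sum_{i<j}U_{ij}(v_i-v_j)^2\ge\sum_ir_iv_i^2 .\qedhere
\]
\end{proof}

\section{Steady states}\label{sec:steady}

\begin{definition}
A measure $\mu\in\prb(\R)$ is a \emph{steady state} if $\int|V'|\dd\mu<\infty$ and $\Lambda_\xi[\mu]=0$ for all $\xi\in C_c^\infty(\R)$.
\end{definition}

The next lemma is a version of a classical computation, see \cite{DKM}.

\begin{lemma}[Structure of steady states]\label{lem:structure}
Let $\mu$ be a steady state, and define $Q_\mu$ by \eqref{eq:Q} with $\mu$ in place of $\mu_V$.
Then $\mu$ has a locally H\"older continuous density $\rho$, the function $u_\mu$ is continuous, and
\[
\pi^2\rho^2=Q_\mu^-,\qquad u_\mu^2=Q_\mu^+\qquad\text{on }\R .
\]
In particular, $u_\mu=0$ on $\supp\mu$.
\end{lemma}
\begin{proof}
Let $k(x,y)=\frac{V'(x)-V'(y)}{x-y}$. Locally uniformly in $x$, the function $k$ and each of its $x$-derivatives are bounded by $C(1+|V'(y)|)$. So $Q_\mu$ is smooth.

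Let $z=x+i\eta$ with $\eta>0$, and $G(z)=\int(z-y)^{-1}\dd\mu(y)$.
By a cut-off and dominated convergence, $\Lambda_\xi[\mu]=0$ also holds for $\xi(y)=(z-y)^{-1}$.
This says that $G(z)^2=\int V'(y)(z-y)^{-1}\dd\mu(y)$, or equivalently
\[
\Big(\frac12V'(x)-G(z)\Big)^2=\frac14V'(x)^2-\int k(x,y)\frac{x-y}{z-y}\dd\mu(y).
\]
The right-hand side is bounded, uniformly in $\eta$ and locally uniformly in $x$.
Hence so is $G$, and $\mu$ has a locally bounded density $\rho$.
As $\eta\downarrow0$, we have $G(z)\to\Hil\mu(x)-i\pi\rho(x)$ for almost every $x$, and so $(u_\mu+i\pi\rho)^2=Q_\mu$ almost everywhere.
Since $Q_\mu$ is real, both identities follow almost everywhere.
The first one shows that $\rho$ has a version in $C^{1/2}_{\mathrm{loc}}$. Then $\Hil\mu$ is continuous, and the identities hold everywhere.
\end{proof}

We recall some facts from \cite[Chapter I]{ST} and \cite[Section 2.6]{AGZ}.
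The energy $\cE$ is narrowly lower semicontinuous and has a unique minimizer $\mu_V$, whose support is compact.
Among compactly supported measures of finite energy, $\mu_V$ is characterized by the existence of a constant $\ell$ such that, outside a set of zero capacity,
\begin{equation}\label{eq:EL}
\zeta:=V-2\int\log|\cdot-y|\dd\mu_V(y)-\ell\ \ge0\ \text{ on }\R,\qquad \zeta=0\ \text{ on }\supp\mu_V .
\end{equation}
Differentiating $\cE[(\mathrm{id}+t\xi)_\#\mu_V]$ at $t=0$ shows that $\mu_V$ is a steady state.
We denote its density by $\rho_V$ and write $u_V=u_{\mu_V}$.
By Lemma \ref{lem:structure}, $\zeta\in C^1$ with $\zeta'=2u_V$, and \eqref{eq:EL} holds without exceptional set.

\begin{proposition}[Non-degenerate potentials]\label{prp:onecut}
The potential $V$ is non-degenerate if and only if there are $a<b$ and a positive function $h\in C^\infty(\R)$ such that $\supp\mu_V=[a,b]$ and
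\begin{equation}\label{eq:h}
\begin{aligned}
\rho_V(x)&=\tfrac1{2\pi}\,h(x)\sqrt{(b-x)(x-a)}&&\text{for }x\in[a,b],\\
u_V(x)&=\tfrac12\sgn(x-a)\,h(x)\sqrt{(x-a)(x-b)}&&\text{for }x\notin[a,b].
\end{aligned}
\end{equation}
\end{proposition}
\begin{proof}
If \eqref{eq:h} holds, then $Q=u_V^2-\pi^2\rho_V^2=\frac14h^2(x-a)(x-b)$ has only simple zeros.

Conversely, let all zeros of $Q$ be simple.
They are isolated and belong to the compact set $\supp\mu_V=\overline{\{Q<0\}}$.
Thus the support is a finite union of disjoint intervals, with $Q<0$ in their interiors and $Q>0$ outside.
If there were a gap between two of them, then $\zeta$ would vanish at both of its ends.
Rolle's theorem would give a zero of $u_V$ in the gap, contradicting $u_V^2=Q>0$.
So the support is an interval $[a,b]$, and $h=2\sqrt{Q/((x-a)(x-b))}$ is smooth and positive.
The sign in \eqref{eq:h} is determined by $u_V(x)\to\pm\infty$ as $x\to\pm\infty$.
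\end{proof}

\begin{proposition}[Uniqueness of the steady state]\label{prp:unique}
If $V$ is non-degenerate, then $\mu_V$ is the only steady state.
\end{proposition}
\begin{proof}
Let $\mu$ be a steady state and $D=F_\mu-F_{\mu_V}$.
This function belongs to $C^{1,1/2}_{\mathrm{loc}}$ and vanishes at $\pm\infty$. An integration by parts gives
\begin{equation}\label{eq:max}
u_V(x)-u_\mu(x)=\mathrm{p.v.}\!\int\frac{D'(y)}{x-y}\dd y=\mathrm{p.v.}\!\int\frac{D(x)-D(y)}{(x-y)^2}\dd y .
\end{equation}
Suppose that $\max D>0$, and let $x_0$ be the smallest point where the maximum is attained.
If $F_\mu$ were constant on an interval ending at $x_0$, then $D$ would be non-increasing there, contrary to the choice of $x_0$.
Hence $x_0\in\supp\mu$ and $u_\mu(x_0)=0$.
Now \eqref{eq:max} gives $u_V(x_0)>0$, so $x_0>b$ by \eqref{eq:h}.
But then $D(x_0)=F_\mu(x_0)-1\le0$, a contradiction.

If $\min D<0$, the same argument at the largest minimum point $x_0$ gives $u_V(x_0)<0$. Then $x_0<a$ and $D(x_0)\ge0$, again a contradiction. Thus $D=0$.
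\end{proof}

\begin{lemma}[Behavior at a multiple zero]\label{lem:double}
If $Q(x_0)=Q'(x_0)=0$, then $|u_V(x)|\le C|x-x_0|$ near $x_0$, and $\int|x-x_0|^{-2}\dd\mu_V(x)<\infty$.
\end{lemma}
\begin{proof}
Assume that $x_0=0$. The first claim follows from $u_V^2=Q^+$.
If $Q''(0)\ge0$, then $\pi^2\rho_V^2=Q^-\le C|x|^3$ near $0$, which gives the second claim.

It remains to exclude $Q''(0)<0$.
In that case $\rho_V(x)=|x|r(x)$ near $0$ with $r$ smooth and positive, and $\Hil\mu_V=\frac12V'$ is smooth near $0$.
The function $\rho_V-r(0)|x|\mathbf 1_{[-1,1]}$ is of class $C^{1,1}$ near $0$, so its transform under $\Hil$ is $C^1$ there.
But the transform of $|x|\mathbf 1_{[-1,1]}$ is $x\log\frac{x^2}{1-x^2}$ for $|x|<1$, which is not differentiable at $0$.
\end{proof}

\section{The logarithmic Sobolev inequality}\label{sec:LSI}

For $\beta=1$ or $\beta=2$, let $\MM_N$ be the probability measure proportional to $\exp(-\frac{\beta N}2\Tr V(M))\dd M$ on real symmetric or Hermitian $N\times N$ matrices, respectively.
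Gradients refer to the Hilbert--Schmidt norm.

\begin{theorem}[Characterization]\label{thm:main}
Let $V$ satisfy \eqref{eq:V}, and let $\beta>0$. The following are equivalent.
\begin{enumerate}
\item[(a)] The potential $V$ is non-degenerate.
\item[(b)] There is $C<\infty$ such that \eqref{eq:LSI} holds for all $N\ge1$ and all bounded Lipschitz $f$.
\item[(c)] There is $C_*<\infty$ such that \eqref{eq:free} holds.
\end{enumerate}
If $\beta\in\{1,2\}$, they are also equivalent to the following.
\begin{enumerate}
\item[(d)] There is $C<\infty$ such that $\Ent_{\MM_N}(F^2)\le\frac CN\int|\nabla F|^2\dd\MM_N$ for all $N\ge1$ and all bounded Lipschitz $F$.
\end{enumerate}
\end{theorem}

We prove (a)$\Rightarrow$(b) in Sections \ref{sec:tools}--\ref{sec:glue}, and (b)$\Rightarrow$(c)$\Rightarrow$(a) in Section \ref{sec:converse}. The equivalence of (b) and (d) is proved in Appendix \ref{sec:matrix}.

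\subsection{Tools}\label{sec:tools}
Test functions are bounded and Lipschitz throughout. We use the following standard facts, see \cite[Section 5.1]{BGL}. For $g\ge0$,
\begin{equation}\label{eq:dual}
\Ent_P(g)=\sup_Z\Big\{\int gZ\dd P-\int g\dd P\,\log\int e^Z\dd P\Big\},
\end{equation}
and so $\Ent_P$ is subadditive. Rothaus' inequality states that $\Ent_P(f^2)\le\Ent_P((f-\int f\dd P)^2)+2\Var_P(f)$.
By the Holley--Stroock lemma, a logarithmic Sobolev inequality survives, with a worse constant, if $P$ is multiplied by a density that is bounded above and away from zero.
Finally, if $g$ vanishes outside a set $\Omega$ with $P(\Omega)=p>0$, then the definition gives
\begin{equation}\label{eq:cond}
\Ent_P(g)=p\,\Ent_{P(\cdot|\Omega)}(g)+\log\frac1p\int g\dd P .
\end{equation}

\begin{lemma}[Bakry--\'Emery criterion]\label{lem:BE}
\cite[Proposition 3.1]{BL}
Let $P$ have a density proportional to $e^{-U}$ on an open convex set $\Omega\subset\R^n$, where $U\in C^2(\Omega)$ and $\nabla^2U\ge\kappa\,\mathrm{Id}$ with $\kappa>0$.
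Then $\Ent_P(f^2)\le\frac2\kappa\int|\nabla f|^2\dd P$.
\end{lemma}

\begin{lemma}[Removal of a small defect]\label{lem:tight}
Let $P$ be absolutely continuous, and assume that $\Ent_P(f^2)\le A\int|\nabla f|^2\dd P+\frac{\log2}2\int f^2\dd P$ for all $f$.
Then $\Ent_P(f^2)\le8A\int|\nabla f|^2\dd P$ for all $f$.
\end{lemma}
\begin{proof}
Let $m$ be a median of $f$ and $g=(f-m)^\pm$.
By \eqref{eq:cond}, $\Ent_P(g^2)\ge\log2\int g^2\dd P$.
Applying the hypothesis for both signs and adding, we get $\Var_P(f)\le\frac{2A}{\log2}\int|\nabla f|^2\dd P$.
Rothaus' inequality now gives the claim with the constant $(2+4/\log2)A\le8A$.
\end{proof}

\begin{lemma}[A rough inequality]\label{lem:rough}
For every $V$ satisfying \eqref{eq:V} and all $N\ge1$,
\[
\Ent_{\PP_N}(f^2)\le\frac CN\int|\nabla f|^2\dd\PP_N+CN^2\int f^2\dd\PP_N .
\]
Moreover, \eqref{eq:LSI} holds for each fixed $N$ with a constant depending on $N$.
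\end{lemma}
\begin{proof}
Choose $R,\kappa>0$ with $V''\ge2\kappa$ for $|x|\ge R$.
There is an even function in $C_c^\infty(\R)$ with integral zero that is at least $\kappa-\min V''$ on $[-R,R]$ and at least $-\kappa$ everywhere.
It is the second derivative of some $w\in C_c^\infty(\R)$, and $(V+w)''\ge\kappa$.

Let $\QQ_N$ be the log-gas with potential $V+w$.
Since $-\log$ is convex, Lemma \ref{lem:BE} shows that $\QQ_N$ satisfies \eqref{eq:LSI} with the constant $4/(\beta\kappa)$.
We have $\dd\PP_N=e^{2S}\dd\QQ_N$, where $S$ equals $\frac{\beta N}4\sum_iw(x_i)$ plus a normalizing constant.
Thus $|S|\le CN^2$ and $|\nabla S|^2\le CN^3$, and
\begin{align*}
\Ent_{\PP_N}(f^2)&=\Ent_{\QQ_N}(f^2e^{2S})-2\int Sf^2\dd\PP_N\\
&\le\frac CN\int|\nabla f+f\nabla S|^2\dd\PP_N+CN^2\int f^2\dd\PP_N .
\end{align*}
This gives the first claim. The second follows from the Holley--Stroock lemma.
\end{proof}

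\subsection{Configurations close to equilibrium}
In this and the next two subsections, $V$ is non-degenerate.
Replacing $V$ by its composition with an affine map, which only rescales the constant in \eqref{eq:LSI}, we assume that $[a,b]=[-2,2]$.

\begin{lemma}[The convexifying weight]\label{lem:phi}
There is a positive $\varphi\in C^\infty(\R)$, constant outside a compact set, such that $(\Xi_{\mu_V}\varphi)'\ge\frac12$ on $\R$.
\end{lemma}
\begin{proof}
By \eqref{eq:h}, the measure $\sigma=h^{-1}\mu_V$ is the semicircle law on $[-2,2]$.
Its transform $\Hil\sigma(x)$ equals $x/2$ on $[-2,2]$, and $\frac12(x-\sgn(x)\sqrt{x^2-4})$ outside.
Together with the second line of \eqref{eq:h}, this yields
\begin{equation}\label{eq:magic}
\frac{u_V(x)}{h(x)}+\Hil\sigma(x)=\frac x2\qquad\text{for all }x\in\R .
\end{equation}
Choose $R\ge3$ and $\kappa>0$ with $V''\ge2\kappa$ for $|x|\ge R$.
For such $x$ we have $u_V'(x)=\frac12V''(x)+\int(x-y)^{-2}\dd\mu_V(y)\ge\kappa$, and $(\Hil\sigma)'$ is bounded.
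Hence there is a constant $A>0$ with
\[
Au_V'+(\Hil\sigma)'\ge\tfrac12\ \text{ for }|x|\ge R,\qquad A\ge1/h\ \text{ for }R\le|x|\le R+1 .
\]
Let $\theta$ be smooth, even and non-decreasing in $|x|$, with $\theta=0$ for $|x|\le R$ and $\theta=1$ for $|x|\ge R+1$. Set
\[
\varphi=\frac{1-\theta}h+\theta A .
\]
Then $\varphi\mu_V=\sigma$, and \eqref{eq:magic} gives
\[
\Xi_{\mu_V}\varphi=u_V\varphi+\Hil(\varphi\mu_V)=(1-\theta)\frac x2+\theta\,(Au_V+\Hil\sigma).
\]
Differentiating and using \eqref{eq:magic} again,
\[
(\Xi_{\mu_V}\varphi)'=\frac{1-\theta}2+\theta\big(Au_V'+(\Hil\sigma)'\big)+\theta'u_V\Big(A-\frac1h\Big).
\]
The last term is non-negative, because $x\theta'\ge0$ and $xu_V\ge0$.
\end{proof}

\begin{proposition}[Local inequality]\label{prp:near}
There is $\eps>0$ such that, for all large $N$, the set $\Omega_N=\{x\in\Delta_N:\delta(x)<\eps\}$ has positive probability and
\[
\Ent_{\PP_N(\cdot|\Omega_N)}(f^2)\le\frac CN\int|\nabla f|^2\dd\PP_N(\cdot|\Omega_N).
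\]
\end{proposition}
\begin{proof}
Take $\varphi$ from Lemma \ref{lem:phi}. For $\mu\in\prb(\R)$ we have
\[
(\Xi_\mu\varphi)'(s)-(\Xi_{\mu_V}\varphi)'(s)=-\int K(s,t)\dd(\mu-\mu_V)(t),\qquad K(s,t)=\int_0^1r\,\varphi''(rs+(1-r)t)\dd r .
\]
The functions $K(s,\cdot)$ are bounded and Lipschitz, uniformly in $s\in\R$.
So the difference tends to zero uniformly in $s$ as $\mu\to\mu_V$ narrowly.
Fix $\eps>0$ such that $d_L(\mu,\mu_V)<\eps$ implies $(\Xi_\mu\varphi)'\ge\frac14$ on $\R$.

For large $N$, the open set $\Omega_N$ contains the point with coordinates $X_{\mu_V}(\frac{i-1/2}N)$, so it has positive probability.
Let $T$ and $U$ be as in Lemma \ref{lem:hess}.
The set $T^{-1}\Omega_N$ is convex by Lemma \ref{lem:levy}, and on it $\nabla^2U\ge\frac{\beta N}8(\min\varphi)\,\mathrm{Id}$ for large $N$.
We apply Lemma \ref{lem:BE} to $f\circ T$ and use $|\nabla(f\circ T)|\le(\max\varphi)\,|\nabla f|\circ T$.
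\end{proof}

Note that $\Omega_N$ puts no upper bound on the distance of a small fraction of the particles from the support. Lemma \ref{lem:phi} covers such outliers because it holds on the whole line.

\subsection{Configurations far from equilibrium}

\begin{proposition}[Lower bound on the dissipation]\label{prp:far}
Let $\eta>0$. For all large $N$ and all $f$ that vanish on $\{\delta<\eta\}$,
\[
\int f^2\dd\PP_N\le\frac C{N^3}\int|\nabla f|^2\dd\PP_N .
\]
\end{proposition}
\begin{proof}
By a cut-off at fixed $N$, we may assume that $f$ has bounded support.
Write $A=\int f^2\dd\PP_N$ and $B=N^{-3}\int|\nabla f|^2\dd\PP_N$.

Let $\xi$ be smooth and bounded with bounded derivative.
For small $|t|$, the map $x\mapsto(x_j+t\xi(x_j))_j$ is a diffeomorphism of $\Delta_N$.
We perform this change of variables in $\int g\,e^{-\beta NE_N}\dd x$,differentiate at $t=0$ and use \eqref{eq:first}. For Lipschitz $g$ with bounded support, this gives the loop equation
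\begin{equation}\label{eq:loop}
\frac{\beta N^2}2\int g\,\Lambda_\xi[\mu_x]\dd\PP_N=\int\sum_j\Big(\xi(x_j)\,\partial_jg+\Big(1-\frac\beta2\Big)\xi'(x_j)\,g\Big)\dd\PP_N .
\end{equation}

\emph{Step 1 (Moment bound).}
Let $m[\mu]=\int|V'|\dd\mu$, and take $\xi=\tanh$ and $g=f^2$.
By \eqref{eq:V}, $\Lambda_\xi[\mu]\ge\frac12m[\mu]-C$.
The right-hand side of \eqref{eq:loop} is at most $2N^2\sqrt{AB}+CNA$. Hence there is $C_1>0$ with
\begin{equation}\label{eq:moment}
\int f^2\,m[\mu_x]\dd\PP_N\le C_1(A+B).
\end{equation}

\emph{Step 2 (Approximate stationarity).}
Let $\xi\in C_c^\infty(\R)$. Then $\Lambda_\xi$ is bounded and narrowly continuous on $\prb(\R)$, and $|\partial_j\Lambda_\xi[\mu_x]|\le C/N$ by \eqref{eq:second}.
Take $g=f^2\Lambda_\xi[\mu_x]$ and set $J=\int f^2\Lambda_\xi[\mu_x]^2\dd\PP_N$.
Then \eqref{eq:loop} gives $J\le C\sqrt{JB}+CA/N$, and so
\begin{equation}\label{eq:approx}
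\int f^2\Lambda_\xi[\mu_x]^2\dd\PP_N\le C_\xi\Big(B+\frac AN\Big).
\end{equation}

\emph{Step 3 (Compactness).}
Since $|V'|\to\infty$ at infinity, the set
\[
\mathcal K=\{\mu\in\prb(\R):m[\mu]\le4C_1,\ d_L(\mu,\mu_V)\ge\eta\}
\]
is narrowly compact. By Proposition \ref{prp:unique}, it contains no steady state.
It is therefore covered by the open sets $\{|\Lambda_\xi|>1\}$, $\xi\in C_c^\infty(\R)$, and hence by finitely many of them, say for $\xi_1,\dots,\xi_n$.
These functions do not depend on $N$. We obtain
\[
1\le\frac{m[\mu_x]}{4C_1}+\sum_{k=1}^n\Lambda_{\xi_k}[\mu_x]^2\qquad\text{whenever }\delta(x)\ge\eta .
\]
Multiply by $f^2$ and integrate. By \eqref{eq:moment} and \eqref{eq:approx}, $A\le\frac14(A+B)+C(B+A/N)$. For large $N$ this implies $A\le CB$.
\end{proof}

\subsection{Sufficiency of non-degeneracy}\label{sec:glue}

\begin{proof}[Proof of (a)$\Rightarrow$(b)]
By Lemma \ref{lem:rough}, it suffices to consider large $N$.
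Take $\eps$ and $\Omega_N$ from Proposition \ref{prp:near}, and define
\[
\vartheta=\frac\pi2\min\Big\{1,\Big(\frac{2\delta}\eps-1\Big)^+\Big\},\qquad f_0=f\cos\vartheta,\qquad f_1=f\sin\vartheta .
\]
Then $f_0$ vanishes outside $\Omega_N$, and $f_1$ vanishes on $\{\delta<\eps/2\}$. By Lemma \ref{lem:levy}, $|\nabla\vartheta|\le\pi/\eps$, so
\[
f_0^2+f_1^2=f^2,\qquad|\nabla f_0|^2+|\nabla f_1|^2\le|\nabla f|^2+\frac{\pi^2}{\eps^2}f^2 .
\]
Proposition \ref{prp:far}, applied to $\sin\vartheta$ with $\eta=\eps/2$, shows that $\PP_N(\Omega_N)\ge1-CN^{-3}$.
Hence \eqref{eq:cond} and Proposition \ref{prp:near} give
\[
\Ent_{\PP_N}(f_0^2)\le\frac CN\int|\nabla f_0|^2\dd\PP_N+\frac C{N^3}\int f^2\dd\PP_N .
\]
For $f_1$, the defect in Lemma \ref{lem:rough} is absorbed by Proposition \ref{prp:far}:
\[
\Ent_{\PP_N}(f_1^2)\le\frac CN\int|\nabla f_1|^2\dd\PP_N+CN^2\int f_1^2\dd\PP_N\le\frac CN\int|\nabla f_1|^2\dd\PP_N .
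\]
By subadditivity of the entropy,
\[
\Ent_{\PP_N}(f^2)\le\frac CN\int|\nabla f|^2\dd\PP_N+\frac CN\int f^2\dd\PP_N .
\]
For large $N$, Lemma \ref{lem:tight} removes the last term.
\end{proof}

\subsection{The free inequality and necessity}\label{sec:converse}
The first implication is Biane's argument \cite{Biane}.
It uses the following consequence of the large deviation principle \cite[Theorem 2.6.1]{AGZ}.
If $W$ satisfies \eqref{eq:V}, and $\PP_N^W$, $Z_N^W$, $\cE_W$ denote the objects with potential $W$, then $N^{-2}\log Z_N^W\to-\frac\beta2\min\cE_W$, and $\mu_x\to\mu_W$ narrowly in $\PP_N^W$-probability.

\begin{proof}[Proof of (b)$\Rightarrow$(c)]
First let $\mu$ have a density in $C_c^\infty(\R)$, and put $L=2\int\log|\cdot-y|\dd\mu(y)$.
Choose $c\in\R$ with $V+c\ge L$, and $\chi\in C_c^\infty(\R)$ with $0\le\chi\le1$ and $\chi=1$ near $\supp\mu$.
The potential $W=\chi L+(1-\chi)(V+c)$ satisfies \eqref{eq:V}.
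We have $W\ge L$ with equality on $\supp\mu$, so $\mu_W=\mu$ by \eqref{eq:EL}.

The function $g=W-V$ is constant outside a compact set, and $g'=-2u_\mu$ on $\supp\mu$. For
\[
f^2=\frac{\mathrm{d}\PP_N^W}{\mathrm{d}\PP_N}=\frac{Z_N}{Z_N^W}\exp\Big(-\frac{\beta N^2}2\int g\dd\mu_x\Big)
\]
we obtain, as $N\to\infty$,
\begin{gather*}
\frac1{N^2}\Ent_{\PP_N}(f^2)\to\frac\beta2\Big(\cE_W[\mu]-\cE[\mu_V]-\int g\dd\mu\Big)=\frac\beta2\big(\cE[\mu]-\cE[\mu_V]\big),\\
\frac1{N^3}\int|\nabla f|^2\dd\PP_N\to\frac{\beta^2}{16}\int(g')^2\dd\mu=\frac{\beta^2}4\cD[\mu].
\end{gather*}
Thus \eqref{eq:free} holds for $\mu$ with $C_*=\beta C/2$.

The general case follows by approximation, since $\cE$ is lower semicontinuous and $\Hil$ is bounded on $L^3$.
If the density $\rho\in L^3$ has compact support, its mollifications converge in $L^3$, and their dissipations converge to $\cD[\mu]$ by H\"older's inequality.
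Now let $\rho\in L^3$ be arbitrary with $\cD[\mu]<\infty$, and let $\rho_R$ be its normalized restriction to $[-R,R]$.
Then $\rho_R\le2\rho$ for large $R$, and $\Hil\rho_R\to\Hil\rho$ in $L^3$, hence in $L^2(\mu)$. Therefore $\cD[\rho_R]\to\cD[\mu]$.
\end{proof}

\begin{proof}[Proof of (c)$\Rightarrow$(a)]
Suppose that $Q(x_0)=Q'(x_0)=0$. We add a small droplet at $x_0$.
Fix a smooth probability density $\psi$ supported in $[-1,1]$, and for small $r>0$ let
\[
\psi_r(x)=\frac1r\,\psi\Big(\frac{x-x_0}r\Big),\qquad\mu=(1-r^2)\mu_V+r^2\psi_r .
\]
We expand the energy around $\mu_V$. By \eqref{eq:EL} and the continuity of the logarithmic potential of $\mu_V$,
\begin{align*}
\cE[\mu]-\cE[\mu_V]&=r^2\int\zeta\psi_r\dd x-r^4\iint\log|x-y|\dd(\psi_r-\mu_V)(x)\dd(\psi_r-\mu_V)(y)\\
&\ge r^4\Big(\log\frac1r-C\Big).
\end{align*}
Next, $u_\mu=u_V+r^2(\Hil\mu_V-\Hil\psi_r)$, where $\Hil\mu_V$ is bounded and $|\Hil\psi_r(x)|\le C/(r+|x-x_0|)$.
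Since $u_V=0$ on $\supp\mu_V$, Lemma \ref{lem:double} gives
\[
\int u_\mu^2\dd\mu_V\le Cr^4\Big(1+\int\frac{\dd\mu_V(x)}{|x-x_0|^2}\Big)\le Cr^4 .
\]
The same lemma gives $|u_\mu|\le Cr$ on $\supp\psi_r$.
Altogether $\cD[\mu]\le Cr^4$, and \eqref{eq:free} fails as $r\to0$.
\end{proof}

\subsection{Exponential equilibration}

\begin{corollary}[Rate of convergence]\label{cor:flow}
Let $V$ be non-degenerate, and let $(\mu_t)_{t>0}$ be a narrowly continuous weak solution of \eqref{eq:FP} with
\begin{equation}\label{eq:EDI}
\cE[\mu_t]+2\int_s^t\cD[\mu_r]\dd r\le\cE[\mu_s]<\infty\qquad\text{for }0<s<t .
\end{equation}
Then $e(t)=\cE[\mu_t]-\cE[\mu_V]$ satisfies $e(t)\le e(s)\exp(-2(t-s)/C_*)$, and the Wasserstein distance satisfies $W_2(\mu_t,\mu_V)\le C\sqrt{e(t)}$.
\end{corollary}
Inequality \eqref{eq:EDI} is the usual energy-dissipation relation; see \cite{BS} for solutions with compactly supported data.
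\begin{proof}
The first claim follows from \eqref{eq:EDI}, \eqref{eq:free} and Gronwall's lemma.
By the Benamou--Brenier formula, the $W_2$-length of the curve on $[t,t+1]$ is at most $\int_t^{t+1}\cD[\mu_r]^{1/2}\dd r\le\sqrt{e(t)/2}$.
Summing a geometric series, its length on $[t,\infty)$ is at most $C\sqrt{e(t)}$.
So the curve has a limit, which is $\mu_V$ by lower semicontinuity of $\cE$.
\end{proof}

\section{Conclusion}
For log-gases on the line, a logarithmic Sobolev inequality of the Gaussian order $1/N$ depends only on the real zeros of $Q$, and not on $\beta$ or on the convexity of $V$.
The pseudo-inverse enters through the convexity of narrow neighborhoods and through the sign of the off-diagonal entries of the Hessian.
Together they reduce the local problem to the scalar identity \eqref{eq:magic}.

Our constant is not explicit, because Proposition \ref{prp:far} relies on compactness.
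We also do not determine how fast the best constant in \eqref{eq:LSI} grows with $N$ when $V$ is degenerate.
Models with several interacting matrices have no ordering of this kind and are not covered by the method.

\appendix
\section{From eigenvalues to matrices}\label{sec:matrix}
Let $\beta\in\{1,2\}$.
Under $\MM_N$ we can write $M=O\diag(x)O^*$, where $x$ has law $\PP_N$ and $O$ is an independent Haar distributed orthogonal or unitary matrix.
The ordered eigenvalues are a $1$-Lipschitz function of $M$, so (d) implies (b).
For the converse, the difficulty is that rotations move $M$ by a large amount when some eigenvalues are large.

Let $P$ be the normalized volume of a closed connected manifold of dimension $n\ge2$ with Ricci curvature at least $\kappa>0$.
By \cite[Section 6.8]{BGL}, $\Ent_P(g^2)\le\frac n2\log\big(1+\frac4{\kappa n}\int|\nabla g|^2\dd P\big)$ whenever $\int g^2\dd P=1$.
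Since $\log(1+t)\le\log\tau+t/\tau$ for $\tau\ge1$, it follows that
\begin{equation}\label{eq:dim}
\Ent_P(g^2)\le\frac2{\kappa\tau}\int|\nabla g|^2\dd P+\frac n2\log\tau\int g^2\dd P\qquad\text{for all $g$ and all }\tau\ge1 .
\end{equation}
The unit sphere of dimension $n$ has $\kappa=n-1$. For the groups $SO(k)$ and $SU(k)$ with the Hilbert--Schmidt metric one may take $\kappa=(k-2)/4$, see \cite[Appendix F]{AGZ}.

\begin{lemma}[Inequality on an orbit]\label{lem:orbit}
Let $N\ge8$, $R>0$, $x\in\R^N$ and $\tau_j=\max(1,x_j^2/R^2)$. Let $\nu_x$ be the law of $O\diag(x)O^*$. Then, for smooth $F$ and a universal constant $C$,
\[
\Ent_{\nu_x}(F^2)\le\frac{CR^2}N\int|\nabla F|^2\dd\nu_x+2N\sum_j\log\tau_j\int F^2\dd\nu_x .
\]
\end{lemma}
\begin{proof}
Relabel so that $|x_1|\ge\dots\ge|x_N|$, and write $M=\sum_jx_jv_jv_j^*$ with the columns $v_j$ of $O$.
Let $m=\lfloor N/2\rfloor$ and $g_j=\EE[F(M)^2\,|\,v_1,\dots,v_j]^{1/2}$. By telescoping,
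\begin{equation}\label{eq:chain}
\Ent_{\nu_x}(F^2)=\sum_{j=1}^m\EE\Ent(g_j^2\,|\,v_1,\dots,v_{j-1})+\EE\Ent(F^2\,|\,v_1,\dots,v_m).
\end{equation}

Fix $j\le m$. Given $v_1,\dots,v_{j-1}$, the vector $v_j$ is uniform on a sphere of dimension between $N/2$ and $2N$.
The function $g_j$ does not change when $v_j$ is multiplied by a scalar of modulus one.
So it suffices to differentiate it in unit directions $w$ orthogonal to $v_1,\dots,v_j$.
Put $A=wv_j^*-v_jw^*$. The rotation $e^{tA}$ fixes $v_1,\dots,v_{j-1}$ and moves $v_j$ with initial velocity $w$. By invariance of the Haar measure,
\[
g_j(v_1,\dots,v_{j-1},e^{tA}v_j)^2=\EE\big[F(e^{tA}Me^{-tA})^2\,\big|\,v_1,\dots,v_j\big].
\]
We have $AM-MA=\tilde wv_j^*+v_j\tilde w^*$ with $\tilde w=(x_j-M)w$, and $|\tilde w|\le2|x_j|$ by the choice of labels.
The Cauchy--Schwarz inequality then gives
\[
|\nabla_{v_j}g_j|^2\le16x_j^2\,\EE\big[|\nabla F(M)\,v_j|^2\,\big|\,v_1,\dots,v_j\big].
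\]
By \eqref{eq:dim} with $\tau=\tau_j$, the $j$th term in \eqref{eq:chain} is at most $\frac{CR^2}N\EE|\nabla F(M)v_j|^2+N\log\tau_j\,\EE F^2$.
Note that $\sum_j|\nabla F(M)v_j|^2=|\nabla F(M)|^2$.

Given $v_1,\dots,v_m$, the law of $M$ is obtained by conjugating a fixed matrix with a Haar element of $SO(N-m)$ or $SU(N-m)$, acting on the orthogonal complement of these vectors.
This group has dimension at most $N^2$ and Ricci curvature at least $N/16$. The gradient of $F$ along it is at most $2|x_{m+1}||\nabla F|$.
By \eqref{eq:dim} with $\tau=\tau_{m+1}$, the last term in \eqref{eq:chain} is at most $\frac{CR^2}N\EE|\nabla F|^2+\frac{N^2}2\log\tau_{m+1}\,\EE F^2$.
Since $\frac N2\log\tau_{m+1}\le\sum_j\log\tau_j$, the lemma follows.
\end{proof}

\begin{proof}[Proof of (b)$\Rightarrow$(d)]
With $w$ from the proof of Lemma \ref{lem:rough}, the function $M\mapsto\Tr(V+w)(M)$ is uniformly convex by Klein's lemma \cite[Lemma 4.4.12]{AGZ}.
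So Lemma \ref{lem:BE} and the Holley--Stroock lemma settle each fixed $N$, and we may take $N$ large.

There is $R_0\ge1$ with $\PP_N(\max_i|x_i|>R_0)\to0$, see \cite[Section 11.1]{PS}.
Let $d(x)$ be the Euclidean distance from $x$ to the cube $[-R_0,R_0]^N$.
This function is $1$-Lipschitz, so (b) and Herbst's argument \cite[Section 5.4]{BGL} give $\PP_N(|d-\EE d|\ge t)\le2e^{-Nt^2/C}$.
Since $\PP_N(d=0)\to1$, it follows that $\EE d\le CN^{-1/2}$ and that $\EE e^{2\gamma Nd^2}$ stays bounded for some $\gamma>0$. Consequently,
\begin{equation}\label{eq:exp}
1\le\EE e^{\gamma Nd^2}\le1+\PP_N(d>0)^{1/2}\big(\EE e^{2\gamma Nd^2}\big)^{1/2}\to1 .
\end{equation}

Let $F$ be smooth and bounded with bounded gradient, and put $f(x)=(\int F^2\dd\nu_x)^{1/2}$. Then $|\nabla f(x)|^2\le\int|\nabla F|^2\dd\nu_x$.
We use Lemma \ref{lem:orbit} with $R=R_0+1$, for which $\sum_j\log\tau_j\le2d(x)^2$. This gives
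\begin{align*}
\Ent_{\MM_N}(F^2)&=\Ent_{\PP_N}(f^2)+\int\Ent_{\nu_x}(F^2)\dd\PP_N(x)\\
&\le\Ent_{\PP_N}(f^2)+\frac CN\int|\nabla F|^2\dd\MM_N+4N\int d^2f^2\dd\PP_N .
\end{align*}
By \eqref{eq:dual} with $Z=\gamma Nd^2$ and by \eqref{eq:exp}, the last term is at most $\frac4\gamma\Ent_{\PP_N}(f^2)+o(1)\int f^2\dd\PP_N$.
Applying (b) to $f$, we arrive at
\[
\Ent_{\MM_N}(F^2)\le\frac CN\int|\nabla F|^2\dd\MM_N+o(1)\int F^2\dd\MM_N ,
\]
where $o(1)$ does not depend on $F$.
By mollification this holds for all bounded Lipschitz $F$, and Lemma \ref{lem:tight} finishes the proof.
\end{proof}

\end{document}
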